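\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\cP{{\mathcal P}}
\def\ee{{\mathrm e}}

\title{Contention resolution for matchings within one percent of the Karp--Sipser bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every fractional matching of every simple graph admits a $0.54$-balanced contention resolution scheme. The previous guarantees were $0.474$ for general graphs (MacRury, Ma and Grammel) and $0.509$ for bipartite graphs (Nuti and Vondr\'ak). By a theorem of Karp and Sipser, no guarantee can exceed $0.5441$. The correlation gap of matchings is thus determined to two decimal places.
\end{abstract}

\section{Introduction}

\emph{Contention resolution} is a basic tool for rounding fractional solutions of packing problems \cite{CVZ}. In the case of matchings, one is given a finite simple graph $G=(V,E)$ and a \emph{fractional matching}, that is, a vector $x\in[0,1]^E$ with $\sum_{e\ni v}x_e\le1$ for all $v\in V$. Let $R$ be the random subgraph containing each edge $e$ independently with probability $x_e$. A \emph{$c$-balanced scheme} is a randomized rule which extracts from $R$ a matching $M$ such that $\PP(e\in M)\ge cx_e$ for all $e$. Write $\nu_w$ for the maximum weight of a matching under edge weights $w\ge0$, and $\nu$ for the maximum size. The achievable vectors $(\PP(e\in M))_e$ form a down-closed polytope, whose support function at $w\ge 0$ is $\EE\nu_w(R)$. Hence a $c$-balanced scheme exists if and only if
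\begin{equation}\label{gap}
\EE\,\nu_w(R)\ \ge\ c\sum_{e\in E}w_ex_e\qquad\text{for all }w\ge0.
\end{equation}
The largest constant $c_\star$ which works for all $G$ and $x$ is the \emph{correlation gap} of matchings. Applied to the constant vector $1/n$ on $K_{n,n}$, the work of Karp and Sipser \cite{KS} gives
\[
c_\star\ \le\ \gamma:=2(1-\lambda)-\lambda^2=0.5440\ldots,\qquad\text{where }\lambda=\ee^{-\lambda}.
\]

In the other direction, Guruganesh and Lee \cite{GL} obtained $0.432$. This was raised slightly by Bruggmann and Zenklusen \cite{BZ}, then to $0.45$ by Pollner, Roghani, Saberi and Wajc \cite{PRSW}, and to $0.474$ by MacRury, Ma and Grammel \cite{MMG}. These methods face barriers well below $\gamma$: monotone schemes cannot reach $0.477$ \cite{BZ}, and schemes which process the edges online in random order cannot exceed $1/2$ \cite{MMG}. Nuti and Vondr\'ak \cite{NV} passed both barriers on bipartite graphs, with the constant $0.509$. They also showed that $\gamma$ is approached when $\max_ex_e\to0$, in which case $R$ is locally a tree. They conjectured that $\gamma$ is the right answer for bipartite graphs, and perhaps for all graphs. We show that this is correct up to a relative error of less than one percent, with no assumption on the graph or on the probabilities.

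\begin{theorem}\label{th:main}
Inequality \eqref{gap} holds with $c=0.54$ for every fractional matching of every finite simple graph. Consequently, a $0.54$-balanced scheme always exists, and $0.54\le c_\star<0.5441$.
\end{theorem}

In particular, offline schemes are strictly stronger than both monotone and random-order schemes on general graphs.

\paragraph{Remark 1.} We do not prove that $c_\star=\gamma$. Our argument loses about $0.002$ in Lemma \ref{lm:vertex} and $0.002$ in Lemma \ref{lm:pair}. Only the degree constraints on $x$ are used, so the result applies to the matching polytope. Under these constraints alone, simplicity cannot be dropped: a triangle whose sides are split into many parallel edges of total mass $1/2$ each has limiting ratio $\frac23(1-\ee^{-3/2})<0.52$.

\paragraph{Remark 2.} Several ingredients come from earlier work. Poisson sampling was used for this problem in \cite{BZ}, and the reduction to unit degrees in \cite{MMG,NV}. The use of pendant vertices goes back to \cite{KS}, and local redistribution of a dual solution appears in \cite{GL}. Identity \eqref{balance} below evaluates one symmetric sum from the two ends of each edge, a device familiar from rigorous work on the cavity method for matchings, see e.g.\ \cite{BLS,Sa}.

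\paragraph{} The proof has three parts. Section 2 replaces $R$ by a smaller Poisson multigraph, and eliminates the weights by sliding a cap through them. Section 3 solves the resulting unweighted problem, up to an explicit loss caused by odd cycles. Section 4 recovers this loss from the edges discarded in Section 2. Decimal constants are always rounded in the safe direction.

\section{Sliding a cap through the weights}

Take two copies of $G$ and join each vertex $v$ to its twin by an edge of weight $0$ and probability $1-\sum_{e\ni v}x_e$. This doubles both sides of \eqref{gap}. Edges with $x_e=0$ can be deleted, and edges with $x_e=1$ are components for which \eqref{gap} is trivial. From now on we therefore assume that
\[
0<x_e<1\quad(e\in E),\qquad\sum_{e\ni v}x_e=1\quad(v\in V).
\]
We set $x_{uv}=0$ when $uv\notin E$, and write $e\sim f$ when $e,f$ are distinct edges with a common endpoint.

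Let $\cP$ be the multigraph with $N_e$ copies of each edge $e$, the $N_e$ being independent Poisson variables with means $x_e$. We will use the Mecke formula $\EE[N_e\,g(\cP)]=x_e\EE[g(\cP+e)]$. Multiplicities are ignored when we speak of matchings, paths and cycles.

Given $F\subseteq E$, call the edges in $F$ \emph{high} and the others \emph{low}. Put
\[
d_v=\sum_{e\in F,\,e\ni v}x_e,\qquad\delta_v=1-d_v,\qquad q_v=\ee^{-\delta_v/2}.
\]
Let $H$ be the high part of $\cP$. Orient each low copy in $\cP$ by a fair coin. Let $S$ be the set of tails of these copies, and $T\supseteq S$ the set of all their endpoints. The events $\{v\in S\}$ have probabilities $1-q_v$, and are independent of each other and of $H$. Define
\[
\Gamma=H-S,\qquad\Phi(F)=\EE\,\nu(\Gamma)+\sum_{v\in V}h(d_v),
\]
where, with $q=\ee^{-(1-d)/2}$,
\[
h(d)=(1-q)\big(1-\ee^{-d/\ee}\big)-k(d),\qquad k(d)=\frac{d\,q^2(1-q)^2}{2(1-d^2q^2)},\qquad k(1)=0.
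\]

\begin{proposition}\label{pr:slide}
With $F_s=\{e:w_e>s\}$, we have $\EE\,\nu_w(\cP)\ge\int_0^\infty\Phi(F_s)\,ds$.
\end{proposition}

The following estimate will be used twice.

\begin{lemma}\label{lm:finner}
Let $(I_y)$ be indicator functions of finitely many independent variables, each variable affecting at most two of them. If $c_y\ge0$ and $\EE I_y\ge\ee^{c_y-1}$ for all $y$, then $\EE\exp(-\sum_yc_yI_y)\le\exp(-\sum_yc_y/\ee)$.
\end{lemma}

\begin{proof}
Finner's inequality \cite{Fi} states that under this dependence assumption, $\EE\prod_yg_y\le\prod_y(\EE g_y^2)^{1/2}$ for non-negative $g_y$. With $g_y=\ee^{-c_yI_y}$,
\[
(\EE g_y^2)^{1/2}\le\exp\Big(-\tfrac12\ee^{c_y-1}(1-\ee^{-2c_y})\Big)=\exp\Big(-\frac{\sinh c_y}{\ee}\Big)\le\ee^{-c_y/\ee}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:slide}]
Call a matching $M$ of $H$ \emph{blocked} if every $M$-augmenting path in $H$ has both ends in $T$. Let $\mu(F)$ be the smallest size of a blocked matching. We first show that
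\begin{equation}\label{layers}
\nu_w(\cP)\ \ge\ \int_0^\infty\mu(F_s)\,ds.
\end{equation}
The function $W(s)=\nu_{w\wedge s}(\cP)$ is continuous and piecewise linear, and goes from $0$ to $\nu_w(\cP)$. Fix $s$ which is neither a weight nor a breakpoint. Take $F=F_s$, and let $M$ be optimal for $w\wedge s$. Then $W'(s)=|M\cap F|$. Suppose that $M\cap F$ has an augmenting path in $H$ with an end outside $T$. That end is not covered by $M$. The other end is either uncovered, or covered by a low edge, whose weight is less than $s$. Removing that edge and augmenting would improve $M$. So $M\cap F$ is blocked, which proves \eqref{layers}.

It remains to show that $\EE\mu(F)\ge\Phi(F)$ for every $F$. Say that $y$ is \emph{pendant at} $t$ if $ty$ is an edge of $H$ and $y$ has no other neighbour in $\cP$. Since $G$ is simple, $y\notin T$. Let $S'$ be the set of $t\in S$ which have a pendant vertex. Apply Lemma \ref{lm:finner} to the $y$ such that $ty\in F$, with $c_y=x_{ty}$ and with $I_y$ indicating that $y$ has no neighbour in $V\setminus\{t\}$. It shows that $t$ has a pendant vertex with probability at least $1-\ee^{-d_t/\ee}$. This event does not involve the low edges at $t$, so
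\begin{equation}\label{pendant}
\EE|S'|\ \ge\ \sum_t(1-q_t)\big(1-\ee^{-d_t/\ee}\big).
\end{equation}

Let $M'$ consist of a maximum matching of $\Gamma$, together with one edge from each $t\in S'$ to a pendant vertex. If $M$ is blocked, then $M\triangle M'$ contains at least $|M'|-|M|$ disjoint $M$-augmenting paths, all with ends in $T$. These paths avoid $S$. Indeed, a path through $t\in S$ would use the edge of $M'$ at $t$, and would end at a pendant vertex. Therefore
\begin{equation}\label{compare}
\mu(F)\ \ge\ \nu(\Gamma)+|S'|-Y,
\end{equation}
where $Y$ is the number of paths of odd length in $\Gamma$ with both ends in $T$.

For a given path to be counted by $Y$, its edges must be present and its vertices must lie outside $S$. Moreover, each end must be the head of a low copy whose tail is off the path. These conditions involve disjoint families of independent Poisson variables. Let $X=(x_{uv}{\bf1}_{uv\in F})_{u,v}$, $Q=\mathrm{diag}(q_v)$ and $\tau_v=q_v(1-q_v)$. Then
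\[
\EE Y\ \le\ \frac12\sum_{j\text{ odd}}\tau^\top X(QX)^{j-1}\tau.
\]
Let $X_0=\mathrm{diag}(d_v)$, so that $-X_0\preceq\pm X\preceq X_0$, and fix $\zeta\in(0,1)$. For symmetric $B$ with $-\zeta X_0\preceq B\preceq\zeta X_0$, we have
\[
\Psi(B):=\sum_{j\ge1}\tau^\top B(QB)^{j-1}\tau=\max_{z\in\mathbb R^V}\big\{(\tau+z)^\top B(\tau+z)-z^\top Q^{-1}z\big\},
\]
because the expression in braces is strictly concave and is stationary when $\tau+z=(I-QB)^{-1}\tau$. Thus $\Psi$ is increasing in $B$, and
\[
\frac{\Psi(\zeta X)-\Psi(-\zeta X)}4\le\frac{\Psi(\zeta X_0)-\Psi(-\zeta X_0)}4=\sum_v\frac{\zeta d_v\tau_v^2}{2(1-\zeta^2d_v^2q_v^2)}\le\sum_vk(d_v).
\]
Letting $\zeta\uparrow1$ gives $\EE Y\le\sum_vk(d_v)$. Together with \eqref{pendant} and \eqref{compare}, this yields $\EE\mu(F)\ge\Phi(F)$.
\end{proof}

\section{The unweighted Poisson multigraph}

Define, for $0\le x<1$,
\[
a(x)=\frac{x\,(0.12+0.038x+0.02x^2)}{1-x},\qquad b(x)=x\,(0.008+0.023x+0.026x^2).
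\]

\begin{proposition}\label{pr:unweighted}
For every $F\subseteq E$,
\[
\Phi(F)\ \ge\ \sum_{e\in F}x_e\big(0.542+b(x_e)\big)-\sum_{\{e,f\}\subseteq F,\ e\sim f}x_ex_f\sqrt{a(x_e)a(x_f)}.
\]
\end{proposition}

We use the Gallai--Edmonds theorem \cite[Section 3.2]{LP}. Let $D=D(\Gamma)$ be the set of vertices missed by some maximum matching. Let $A$ be the set of their neighbours outside $D$, and $C$ the set of remaining vertices. Each component $B$ of $\Gamma[D]$ is \emph{factor-critical}, meaning that $B-v$ has a perfect matching for every $v\in B$. Every maximum matching matches all but one vertex of $B$ inside $B$, and
\begin{equation}\label{GE}
\nu(\Gamma)=|A|+\frac{|C|}2+\sum_B\frac{|B|-1}2.
\end{equation}
Write $\|B\|$ for the number of edges of $B$, counted with multiplicity, and set
\[
L=\sum_B\Big(0.56\,\|B\|-\frac{|B|-1}2\Big).
\]
Finally, for $u\in V$, let $m_u\in[0,d_u]$ be the sum of $x_{uv}$ over those $v\in D(\Gamma-u)$ with $uv\in F$. Here $\Gamma-u=\Gamma$ if $u\in S$. Put
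\[
Z(m,d)=\ee^{-(1-d)/2}\Big(1-\ee^{-m}\big(1+\tfrac m2-0.28\,d\big)\Big)-0.28\,m.
\]

\begin{lemma}\label{lm:account}
$\EE\,\nu(\Gamma)\ge\sum_u\EE Z(m_u,d_u)+\sum_{e\in F}x_eb(x_e)-\EE L$.
\end{lemma}

\begin{proof}
For $u\notin S$, let $n_u$ be the number of edges of $\Gamma$ from $u$ to $D(\Gamma-u)$, with multiplicity. The graph $\Gamma-u$ is independent of the event $\{u\in S\}$. Given $\Gamma-u$ and $u\notin S$, the variable $n_u$ is Poisson with mean $m_u$. Also, $u\in D$ if and only if $n_u=0$. Let $C_2=\{u\in C:n_u\ge2\}$. By \eqref{GE},
\begin{equation}\label{cover}
\nu(\Gamma)\ \ge\ \sum_{u\notin S}\frac{n_u\wedge2}2-\frac{|C_2|}2+\sum_B\frac{|B|-1}2,
\end{equation}
and the first sum has expectation $\sum_uq_u\EE[1-\ee^{-m_u}(1+m_u/2)]$. Since $\PP(v\in D)=q_v\EE\ee^{-m_v}$, summing over ordered pairs $(u,v)$ with $uv\in F$ gives
\begin{equation}\label{balance}
\sum_u\EE\big[m_u-d_uq_u\ee^{-m_u}\big]=\sum_{(u,v)}x_{uv}\Big(\PP\big(v\in D(\Gamma-u)\setminus D\big)-\PP\big(v\in D\setminus D(\Gamma-u)\big)\Big).
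\end{equation}
We estimate both probabilities by the Mecke formula. Write $\Gamma'=\Gamma+uv$ for $u,v\notin S$.

Suppose that $v\in D\setminus D(\Gamma-u)$. Then $u\notin S$ and
\[
\nu(\Gamma-u)>\nu(\Gamma-u-v)\ge\nu(\Gamma-v)-1=\nu(\Gamma)-1.
\]
So $u\in D$ and $\nu(\Gamma')=\nu(\Gamma)$, whence $u,v\in D(\Gamma')$. The negative terms in \eqref{balance} therefore add up to at most $2\,\EE\sum_B\|B\|$ in absolute value.

Suppose next that $v\in D(\Gamma-u)$ and that $u$ belongs to the set $C_2$ of the graph $\Gamma'$. Then $n_u\ge1$ in $\Gamma$, so $\nu(\Gamma)=\nu(\Gamma')$. As $C$ has no neighbour in $D$, we have $v\notin D(\Gamma')$, and hence $v\notin D(\Gamma)$. The positive terms in \eqref{balance} therefore add up to at least $\EE\sum_{u\in C_2}n_u$.

Multiplying \eqref{balance} by $0.28$ and combining it with \eqref{cover}, we obtain
\[
\EE\,\nu(\Gamma)\ \ge\ \sum_u\EE Z(m_u,d_u)+\EE\sum_{u\in C_2}(0.28\,n_u-0.5)-\EE L.
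\]
The terms of the middle sum are positive. Keep only those coming from components of $\Gamma$ with two vertices. Given $uv\in F$ with $x_{uv}=x$, the probability that $u,v$ lie outside $S$ and meet no other edge of $H$ is at least $\ee^{-2(1-x)}$. So this edge contributes at least
\[
2\ee^{x-2}\sum_{j\ge2}(0.28j-0.5)\frac{x^j}{j!}\ \ge\ \ee^{x-2}x^2\big(0.06+0.113x+0.051x^2\big)\ \ge\ x\,b(x).\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:blossom}
$\EE L\le\sum_{\{e,f\}\subseteq F,\ e\sim f}x_ex_f\sqrt{a(x_e)a(x_f)}$.
\end{lemma}

\begin{proof}
Call an odd cycle $O$ in a component $B$ \emph{nice} if $B-V(O)$ has a perfect matching. Every edge $uv$ of a factor-critical graph lies on a nice cycle. Indeed, perfect matchings of $B-u$ and $B-v$ determine an alternating path of even length from $u$ to $v$, which $uv$ closes.

Let $E_B$ be the edge set of $B$ without multiplicities. By Lov\'asz's ear theorem \cite[Section 5.5]{LP}, $B$ is built from one vertex by attaching $|E_B|-|B|+1$ ears of odd length, and all intermediate graphs are factor-critical. Each ear has an edge on a nice cycle of the graph obtained just after attaching it. This cycle remains nice in $B$, because the interior of each later ear has a perfect matching. So $B$ has at least $|E_B|-|B|+1$ nice cycles. Since
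\[
0.56\,\|B\|-\frac{|B|-1}2=\frac{|E_B|-|B|+1}2+0.06\,|E_B|+0.56\sum_{e\in E_B}(N_e-1),
\]
we deduce, with $\alpha_\ell=0.5+0.06\,\ell$, that
\begin{equation}\label{cycles}
L\ \le\ \sum_{O\text{ nice}}\Big(\alpha_{|O|}+0.56\sum_{e\in O}(N_e-1)\Big).
\end{equation}

Fix a cycle $O\subseteq F$ of odd length $\ell$. For $y\notin V(O)$, let $c_y$ be the total $x$-mass of the high edges from $y$ to $V(O)$. Let $I_y$ indicate that $y\notin S$ and that $y$ has no $H$-neighbour outside $V(O)$. Then $\EE I_y\ge\ee^{c_y-1}$.

If $O$ is nice, no vertex $y$ with $I_y=1$ is adjacent to $O$ in $H$. To see this, take a maximum matching of $\Gamma$ missing a vertex of $O$, and rearrange it inside $B$ so that none of its edges leaves $V(O)$. It then misses $y$, and rotating it along $O$ would allow us to match $y$ as well.

Let $\xi$ be the total $x$-mass of the high edges with both ends in $V(O)$, and $\rho=\ee^{-1/\ee}$. By Lemma \ref{lm:finner}, the probability that $O$ avoids $S$ and has no such neighbour is at most
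\[
\exp\Big(-\frac12\sum_{v\in V(O)}\delta_v-\frac1\ee\sum_yc_y\Big)\ \le\ \rho^\ell\ee^{2\xi/\ee}.
\]
This event is independent of $(N_e)_{e\in O}$. With $p=1-\ee^{-x_e}$, we have $\EE[N_e-1\mid N_e\ge1]=x_e/p-1$. Using $1+z\le\ee^z$, we find that the expected contribution of $O$ to \eqref{cycles} is at most
\begin{equation}\label{onecycle}
\alpha_\ell\,\rho^\ell\,\ee^{2\xi/\ee}\prod_{e\in O}x_e\varphi_\ell(x_e),\qquad\varphi_\ell(x)=\frac{1-\ee^{-x}}x\exp\Big(\frac{0.56}{\alpha_\ell}\Big(\frac x{1-\ee^{-x}}-1\Big)\Big).
\end{equation}

Consider the $2\ell$ cyclic labellings $v_1,\dots,v_\ell$ of $O$. Write $x_j=x_{v_jv_{j+1}}$, and let $\beta_j$ be the $x$-mass of the high edges from $v_j$ to $\{v_1,\dots,v_{j-1}\}$. Then $\beta_2=x_1$ and $\beta_2+\dots+\beta_\ell=\xi$, and the average of $\beta_\ell$ over all labellings is $2\xi/\ell$. Set
\[
\sigma_\ell=\frac{2\ell}{\ee(\ell-2)},\qquad\omega_\ell(x)=x\,\ee^{\sigma_\ell x}\varphi_\ell(x)^\ell.
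\]
Since each $x_j$ runs uniformly over the edges of $O$, the quantity \eqref{onecycle} is the geometric mean, over all labellings, of
\[
\alpha_\ell\,\rho^\ell\,x_1x_2\sqrt{\omega_\ell(x_1)\omega_\ell(x_2)}\ \prod_{j=3}^{\ell-1}x_j\ee^{\sigma_\ell\beta_j}.
\]
Bound this by the arithmetic mean and sum over $O$. Then sum out $v_\ell,v_{\ell-1},\dots,v_4$ in this order. As the vertices are distinct, the sum of $x_j$ over $v_{j+1}$ is at most $1-\beta_j$. Each step thus costs a factor of at most $\kappa_\ell=\max_{0\le\beta\le1}(1-\beta)\ee^{\sigma_\ell\beta}$. The remaining triples $(v_1,v_2,v_3)$ list each pair $\{e,f\}$ twice. By Cauchy--Schwarz in $\ell$, the lemma follows once we show that
\begin{equation}\label{abound}
\sum_{\ell=3,5,7,\dots}\frac{\alpha_\ell}\ell\,\rho^\ell\kappa_\ell^{\ell-3}\,\omega_\ell(x)\ \le\ a(x).
\end{equation}

We have $\kappa_5^2\le1.0456$, $\kappa_7^4\le1.002$, and $\kappa_\ell=1$ for $\ell\ge9$. The coefficient of $\omega_\ell$ is thus at most $0.0752$ for $\ell=3$ and $0.0266$ for $\ell=5$. The others add up to at most $0.0101+\frac{\alpha_9}9\rho^9/(1-\rho^2)\le0.0182$. Next,
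\[
\log\frac{1-\ee^{-x}}x\le-\frac x2+\frac{x^2}{24},\qquad\frac x{1-\ee^{-x}}\le1+\frac x2+\frac{x^2}{12}.
\]
Hence $\log(\omega_\ell(x)/x)$ is at most
\[
1.943x+0.331x^2,\qquad0.477x+0.5x^2,\qquad-0.339x+0.647x^2
\]
for $\ell=3$, $\ell=5$ and $\ell\ge7$ respectively. (For $\ell\ge7$, the bound on $\log\varphi_\ell$ is negative and decreases with $\ell$.) The first expression is at most $2x+\frac23x^3\le\log\frac{1+x}{1-x}$. For the other two, use $\log(1-x)\le-x-\frac{x^2}2-\frac{x^3}3$. The left side of \eqref{abound}, multiplied by $(1-x)/x$, is therefore at most
\[
0.0752(1+x)+0.0266\,\ee^{-0.523x}+0.0182\,\ee^{-1.32x}\ \le\ 0.12+0.038x+0.02x^2,
\]
where we used $\ee^{-z}\le1-z+z^2/2$.
\end{proof}

\begin{lemma}\label{lm:vertex}
For $0\le m\le d\le1$, we have $Z(m,d)+h(d)\ge0.271\,d$.
\end{lemma}

\begin{proof}
Write $\delta=1-d$ and $q=\ee^{-\delta/2}$, and suppose first that $d\le\frac12$. Since $(\ee^m-1)/m\le1/(1-m/2)\le1/(1-0.56d)$,
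\[
\partial_mZ=q\,\ee^{-m}\big(\tfrac12+\tfrac m2-0.28d\big)-0.28\ \ge\ q\big(\tfrac12-0.28d\big)-0.28.
\]
The function $q(\frac12-0.28d)$ is log-concave in $d$, and exceeds $0.28$ at $d=0$ and $d=\frac12$. So $Z(m,d)\ge Z(0,d)=0.28\,qd$. Put $u=1-q\le\delta/2$. We have
\[
1-\ee^{-d/\ee}\ge d\,(0.3678-0.0677d),\qquad u(1-u)^2\le\frac4{27},\qquad\frac1{1-d^2q^2}\le1+0.36d.
\]
It follows that $Z+h\ge d\,[0.28-u(0.0944d-0.0137)]$. This suffices, because $\frac12(1-d)(0.0944d-0.0137)<0.009$ on $[0,\frac12]$.

Suppose now that $\delta\le\frac12$. With $z=m+\delta/2\in[0,1]$ and $f_c(z)=1-\ee^{-z}(c+z/2)-0.28z$, we can write
\[
Z(m,d)+h(d)=f_{0.72+0.03\delta}(z)+0.14\,\delta-(1-q)\ee^{-d/\ee}-k(d).
\]
The function $f_c$ is convex on $[0,2-2c]$ and concave afterwards. So its minimum on $[0,1]$ is bounded below using one tangent line and the value at $1$. We have
\[
\begin{array}{lll}
f_{0.72}(0.37)>0.27128,&|f'_{0.72}(0.37)|<0.00026,&f_{0.72}(1)>0.27118,\\
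f_{0.735}(0.25)>0.26023,&0<f'_{0.735}(0.25)<0.00037,&f_{0.735}(1)>0.265.
\end{array}
\]
Thus $f_{0.72}\ge0.27118$ and $f_{0.735}\ge0.26013$ on $[0,1]$. By linearity in $c$, we get $f_{0.72+0.03\delta}\ge0.27118-0.0221\delta$. It remains to check that
\begin{equation}\label{remain}
(1-q)\ee^{-d/\ee}+k(d)\ \le\ 0.00018+0.3889\,\delta.
\end{equation}
The first term equals $\delta\rho\int_0^{1/2}\ee^{\delta(1/\ee-s)}ds$. The integral is convex in $\delta$, and evaluating it at $0$ and $\frac12$ bounds this term by $\delta(0.3462+0.044\delta)$. For the second term, assume $\delta>0$ and put $v=(\ee^{\delta/2}-1)/\delta$. Then
\[
k(d)=\frac\delta2\cdot\frac{qv^2}{1+v}\cdot\frac{dq^2}{1+dq}.
\]
Since $2v\le1/(1-\delta/4)\le\ee^{0.3\delta}$ and $1+v\ge\frac32(2v)^{1/3}$, the middle factor is at most $\frac16$. Since $q^3\le d$, the last factor is at most $\frac12\sqrt{dq^3}\le d/2$. So $k(d)\le\delta(1-\delta)/24$. The left side of \eqref{remain} is therefore at most $0.3891\,\delta$, which is enough as $\delta\le\frac12$.
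\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:unweighted}]
Combine Lemmas \ref{lm:account}, \ref{lm:blossom} and \ref{lm:vertex}, and note that $\sum_vd_v=2\sum_{e\in F}x_e$.
\end{proof}

\section{From Poisson to Bernoulli sampling}

An edge appears in $\cP$ with probability $1-\ee^{-x_e}$, and in $R$ with the larger probability $x_e$. We now bound from below the value of the missing edges. Put $\theta=0.632<1-1/\ee$ and
\[
t(x)=\frac{-\log(1-x)}x-1=\frac x2+\frac{x^2}3+\cdots,\qquad J(x,y)=\int_0^{t(x\wedge y)}\ee^{-(2-x)(1+t)}\,dt.
\]

\begin{proposition}\label{pr:interpolate}
For all $w\ge0$,
\[
\EE\,\nu_w(R)-\EE\,\nu_w(\cP)\ \ge\ \sum_ew_ex_e\Big(J(x_e,x_e)+\frac\theta2\sum_{f\sim e}x_f(1-2x_f)J(x_e,x_f)\Big).
\]
\end{proposition}

\begin{proof}
Let $\cP_t$ be the Poisson multigraph with means $r_e=x_e(1+t\wedge t(x_e))$. Then $\cP_0$ has the law of $\cP$, and for large $t$ the support of $\cP_t$ has the law of $R$. Call $e$ \emph{active} if $t<t(x_e)$, and write $\Delta_e(K)=\nu_w(K+e)-\nu_w(K)\ge0$. For all but finitely many $t$,
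\begin{equation}\label{derivative}
\frac d{dt}\EE\,\nu_w(\cP_t)=\sum_{e\text{ active}}x_e\,\EE\Delta_e(\cP_t).
\end{equation}
Fix such a $t$. For $e=uv$, let $\pi_e$ be the probability that $u$ and $v$ are both isolated in $\cP_t$, so that $\pi_e\ge\ee^{-(2-x_e)(1+t)}$. Set
\[
g(u,v)=\EE\big[\Delta_e(\cP_t);\ u\text{ is isolated and }v\text{ is not}\big].
\]
Then $\EE\Delta_e(\cP_t)\ge w_e\pi_e+g(u,v)+g(v,u)$.

For distinct active edges $e=uv$ and $f=uz$, let $\mathcal E_{ef}$ be the event that $u,v$ are isolated and $z$ is not. On this event,
\[
w_e\ \le\ \nu_w(\cP_t+f+e)-\nu_w(\cP_t)\ =\ \Delta_f(\cP_t)+\Delta_e(\cP_t+f).
\]
For fixed $f$ and $u$, the degree constraint at $u$ gives
\[
\sum_ex_e\,\EE[\Delta_f(\cP_t);\mathcal E_{ef}]\ \le\ g(u,z).
\]
For fixed $e$ and $u$, the bound $x_f\le r_f$ and the Mecke formula give
\[
\sum_fx_f\,\EE[\Delta_e(\cP_t+f);\mathcal E_{ef}]\le\EE[\Delta_e(\cP_t);\ v\text{ is isolated},\ \deg u=1]\le g(v,u).
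\]
Summing over ordered pairs of adjacent active edges, we obtain
\[
\sum_{(e,f)}x_ex_fw_e\,\PP(\mathcal E_{ef})\ \le\ 2\sum_{uv\text{ active}}x_{uv}\big(g(u,v)+g(v,u)\big).
\]
Write $f'=vz$ for the third side of the triangle $uvz$. Then
\[
\PP(\mathcal E_{ef})\ \ge\ \pi_e\big(1-\ee^{-(1-x_f-x_{f'})}\big)\ \ge\ \theta\pi_e(1-x_f-x_{f'})\ \ge\ 0.
\]
So \eqref{derivative} is at least
\[
\sum_{e\text{ active}}w_ex_e\,\ee^{-(2-x_e)(1+t)}\Big(1+\frac\theta2\sum_{f\sim e,\ f\text{ active}}x_f(1-x_f-x_{f'})\Big).
\]
If $f'$ is not active, then $x_{f'}\le x_f$, because $t(\cdot)$ is increasing. If it is active, then it also appears in the inner sum, and $2x_fx_{f'}\le x_f^2+x_{f'}^2$. We may therefore replace $x_{f'}$ by $x_f$ throughout that sum. Integrating over $t$ completes the proof.
\end{proof}

To compare this gain with the loss in Proposition \ref{pr:unweighted}, we spread it over the neighbouring edges. Define
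\[
U(x,y)=\frac{0.002+b(x)+J(x,x)}{1-x}+\theta(1-2y)J(x,y).
\]

\begin{lemma}\label{lm:pair}
If $x,y>0$ and $x+y\le1$, then $U(x,y)\ge0$ and
\[
U(x,y)+U(y,x)\ \ge\ 2\sqrt{a(x)a(y)}.
\]
\end{lemma}

\begin{proof}
The first claim follows from $J(x,y)\le J(x,x)$. Next, $(2-x)t(x)\ge x+x^2/6$, so
\[
J(x,x)\ \ge\ \frac{\ee^x-\ee^{-x^2/6}}{\ee^2(2-x)}\ \ge\ \frac{x+\frac76x^2+\frac34x^3}{2\ee^2}\ \ge\ j(x):=x\,(0.0676+0.0789x+0.05x^2).
\]
The first term of $U(x,y)$ is thus at least $a(x)-\phi(x)$, where
\[
\phi(x):=a(x)-\frac{0.002+b(x)+j(x)}{1-x}=-0.002+0.0424x-0.0215x^2-\frac{0.0775x^3}{1-x}.
\]
Assume that $y=x+\eta$ with $\eta\ge0$. Then $x\le\frac12$ and $J(y,x)\ge J(x,y)=J(x,x)$. So the second terms of $U(x,y)$ and $U(y,x)$ add up to at least $1.264(1-x-y)j(x)$, and
\[
U(x,y)+U(y,x)-2\sqrt{a(x)a(y)}\ \ge\ 1.264(1-x-y)j(x)+\big(\sqrt{a(y)}-\sqrt{a(x)}\big)^2-\phi(x)-\phi(y).
\]
The function $\phi$ is concave. Moreover, $(\sqrt a)'(s)\ge\sqrt{0.03/(s(1-s)^3)}\ge0.53$ on $(0,1)$. Hence the right side is at least
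\begin{equation}\label{quadratic}
\big[1.264(1-2x)j(x)-2\phi(x)\big]-\big[1.264\,j(x)+\phi'(x)\big]\eta+0.28\,\eta^2.
\end{equation}
Expand $x^3/(1-x)=x^3+x^4+\cdots$. The second bracket is at most $0.0424+0.0425x-0.132x^2\le0.046$. The last two terms of \eqref{quadratic} therefore add up to at least $-0.046^2/1.12>-0.0019$. The first bracket is at least
\[
0.004-0.029x^2+0.018x^3+0.028x^4+0.155x^5\ \ge\ 0.004-0.029x^2+0.13x^4\ >\ 0.0023,
\]
where we used $0.018x^3+0.155x^5\ge0.105x^4$. So \eqref{quadratic} is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We have $w_e=\int_0^\infty{\bf1}_{e\in F_s}\,ds$ and $\sum_{f\sim e}x_f=2(1-x_e)$. Propositions \ref{pr:slide}, \ref{pr:unweighted} and \ref{pr:interpolate} thus show that $\EE\,\nu_w(R)-0.54\sum_ew_ex_e$ is at least
\[
\int_0^\infty\Bigg(\frac12\sum_{e\in F_s}\sum_{f\sim e}x_ex_f\,U(x_e,x_f)-\sum_{\{e,f\}\subseteq F_s,\ e\sim f}x_ex_f\sqrt{a(x_e)a(x_f)}\Bigg)ds.
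\]
Adjacent edges satisfy $x_e+x_f\le1$, so Lemma \ref{lm:pair} applies. Its first claim allows us to discard the terms with $f\notin F_s$. Its second claim then shows that each pair $\{e,f\}\subseteq F_s$ makes a non-negative contribution. This proves \eqref{gap} with $c=0.54$.
\end{proof}

\end{document}
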